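\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\L{{\bf L}}
\def\C{{\cal C}}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\V{{\cal V}}
\def\ve{\varepsilon}
\def\sa{{\sf a}}
\def\sfb{{\sf b}}
\def\bh{{\bf h}}
\def\v{\medskip\noindent}
\def\endproof{\hfill$\square$\medskip}

\begin{document}
\title{\bf Grid Locking and Wrong Shock Speeds in the Godunov Scheme for Gas Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Godunov scheme for Lagrangian gas dynamics can converge to a limit which is not a weak solution. The approximations are conservative, dissipate entropy and stay uniformly close to a constant. Their pressure and velocity converge strongly, but to a shock with the wrong speed and the wrong pressure. For a generic equation of state and a dense set of Courant numbers, this happens on open sets of arbitrarily weak piston problems. On these sets the computed shock moves at a fixed rational multiple of $\Delta x/\Delta t$ and does not respond to changes in the piston velocity. Wrong limits are also obtained for analytic equations of state, including the van der Waals gas.
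\end{abstract}

\section{Introduction}

Consider the equations of gas dynamics in Lagrangian coordinates
\begin{equation}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad E_t+(pu)_x=0 .
\end{equation}
Here $v$ is the specific volume, $u$ the velocity, $p$ the pressure, and $E=e+u^2/2$ the total energy. This is the system for which Godunov devised his scheme \cite{God}. With $U=(v,u,E)$, $\Delta x=\ve$ and $\Delta t=\lambda\ve$, the scheme reads
\begin{equation}\label{god}
U^{n+1}_j=U^n_j-\lambda\,(F^n_{j+1/2}-F^n_{j-1/2}),\qquad F=(-u^*,\,p^*,\,p^*u^*),
\end{equation}
where $p^*,u^*$ are the intermediate pressure and velocity in the exact solution of the Riemann problem between two adjacent cells.

Solutions with small total variation are well understood \cite{Bbook}, but much less is known about the convergence of fully discrete schemes to them. For isentropic flow one can use compensated compactness \cite{DCL}. For general systems, Baiti, Bressan and Jenssen \cite{BBJ} showed that the total variation of Godunov approximations can become arbitrarily large, and left open whether the scheme nevertheless converges to the right solution. Bressan, Chiri and Shen \cite{BCS} then obtained {\it a posteriori} error bounds, valid when the computed solution passes certain tests. By the uniqueness theorems in \cite{BG,BDL}, one of these tests suffices for convergence: the total variation should remain small.

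One may hope that this test is only a technical device, and that a bounded, conservative, entropy dissipating approximation of a weak shock is always right, at least on average. The theorem of Lax and Wendroff \cite{LW} is often read in this way, although it assumes strong convergence. Our aim is to show that this hope fails, for (\ref{euler})-(\ref{god}).

We describe the equation of state near a base state $(p_0,h_0)$ by
\[
v=V(p,h),\qquad e+pv=H(p,h)\doteq h+\int_{p_0}^pV(p',h)\,dp' .
\]
Thus $h$ labels the isentropes by their enthalpy at pressure $p_0$. The sound speed is $c=(-V_p)^{-1/2}$. Our basic assumption is
\begin{itemize}
\item[{\bf (A)}] $V$ is $\C^\infty$, with $V_p<0<V_{pp}$, on a fixed compact rectangle centered at $(p_0,h_0)$.
\end{itemize}
Call $\V$ the set of such functions, with the $\C^\infty$ topology. Under {\bf (A)} the system is strictly hyperbolic, with speeds $-c,0,c$. The outer fields are genuinely nonlinear and the middle one is linearly degenerate. Near the base state, a suitable decreasing function of $h$ is a strictly convex entropy.

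We study the piston problem. At $t=0$ the half line $x>0$ is filled with gas at rest in the state $(p_+,h_+)$, and the boundary $x=0$ has constant velocity $u_*>0$. In (\ref{god}) we thus take $j\ge0$ and $u^*_{-1/2}=u_*$. By reflection, this is the same as the Riemann problem on $\R$ with velocity $2u_*$ on the left and $0$ on the right. The exact solution is a single shock. Its speed $\Sigma$ is a strictly increasing function of $u_*$, and the pressure behind it is $p_++\Sigma u_*$. We denote by $U^\ve$ the piecewise constant function generated by the scheme.

\begin{definition}\label{d:lock}
The scheme {\bf locks at $\sigma\in\,]0,1[$} on the data $(p_+,h_+,u_*)$ if the following holds.
\begin{itemize}
\item[(i)] All states $U^n_j$ are well defined and remain in a compact set where $\lambda c<1$.
\item[(ii)] For every $t>0$, as $\ve\to0$ one has the convergence in $\L^1$
\[
(p^\ve,u^\ve)(t,x)~\to~\begin{cases}(p_++\sigma u_*/\lambda,\ u_*)&\hbox{if } x<\sigma t/\lambda,\\ (p_+,\,0)&\hbox{if } x>\sigma t/\lambda .\end{cases}
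\]
\end{itemize}
If in addition $\sigma/\lambda\ne\Sigma$, we say that the data are {\bf misresolved}.
\end{definition}

When the scheme locks, the conservation form (\ref{god}) shows that $v^\ve,E^\ve$ converge weakly, to piecewise constant functions with a jump along $x=\sigma t/\lambda$. For small misresolved data this limit is not a weak solution of (\ref{euler}). Indeed, a small Rankine-Hugoniot jump that moves forward and raises the velocity by $u_*$ has speed $\Sigma$.

\begin{theorem}\label{t:1}
There is a residual subset of $\V$ on which the following holds. Let $\sigma=P/Q\in\,]0,1[$ be any fraction in lowest terms with $P\ge2$, and let $\lambda=\sigma/c(p_0,h_0)$. Then every neighborhood of $(p_0,h_0,0)$ contains a nonempty open set of data $(p_+,h_+,u_*)$ which are misresolved, the scheme locking at $\sigma$. Each of these data remains misresolved under sufficiently small changes of $\lambda$ and $V$.
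\end{theorem}

In particular, the computed shock speed is constant on a whole interval of piston velocities. By Baire's theorem, for these equations of state there are arbitrarily weak misresolved data for a residual set of Courant numbers $\lambda c(p_0,h_0)\in\,]0,1[$. The next result applies to explicit equations of state.

\begin{theorem}\label{t:2}
Let $V\in\V$ be real analytic, and assume that at the base state
\begin{equation}\label{nondeg}
V_{hh}\ne0,\qquad V_h\ne k\doteq-\frac{V_{pp}}{4V_p}\,.
\end{equation}
Let $\sigma=1-1/q$, with $q$ a sufficiently large integer, and $\lambda=\sigma/c(p_0,h_0)$. Then, for all sufficiently small $s>0$ outside a countable set, there is a piston velocity $u_*=O(s)$ such that the data $(p_0-s/2,\,h_0,\,u_*)$ are misresolved.
\end{theorem}

The first condition in (\ref{nondeg}) says that the isobar through the base state is curved in the $v$-$e$ plane. For a diatomic van der Waals gas, $e=\frac52(p+a_0v^{-2})(v-b_0)-a_0v^{-1}$ with $a_0>0$, and both conditions hold at all sufficiently dilute states. Indeed, $e_{vv}=3a_0v^{-3}+O(v^{-4})$ along an isobar, while $p(V_h-k)$ is close to its ideal gas value $(3\gamma-5)/(4\gamma)$, with $\gamma=7/5$.

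The mechanism is the following. A discrete shock with speed $P/Q$ meets the cells in $P$ different ways, and heats them by different amounts. Since contact discontinuities are stationary and are resolved exactly, this periodic wake is never damped. If $V_{hh}\ne0$, the wake changes the averaged jump conditions, by an amount that depends on the position of the shock relative to the grid. The shock can then settle at a position where these modified conditions match the piston.

The closest earlier result is \cite{BBJ}, which builds on Serre's analysis of resonant discrete shocks \cite{Se96}. There the oscillations decay downstream. Oscillations and heating errors behind captured shocks are familiar in computations \cite{AR,Noh}, and numerical evidence of misconvergence in two space dimensions was given in \cite{El}. Our construction of discrete shocks on a center manifold follows Majda and Ralston \cite{MR}; see \cite{LY} for irrational speeds. The stability proof adapts to the scheme the weighted relative entropy with shift of Kang and Vasseur \cite{KV}. That frozen oscillations modify the effective equation of state is known from \cite{Se91}, and the pinning of fronts by a lattice is known for reaction-diffusion equations \cite{Ke}.

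\begin{remark}{\rm The zero characteristic speed is essential here. Our results do not settle the convergence of the Lax-Friedrichs scheme, or of the upwind scheme with speeds in $]0,1[$ considered in \cite{BCS}. They do not apply to the ideal gas, for which $V_{hh}=0$. We give no lower bound on the error in the shock speed, and expect it to be very small for weak shocks.}
\end{remark}

Section~\ref{s:2} collects formulas for one step of the scheme. In Section~\ref{s:3} we construct the discrete shocks, and in Section~\ref{s:4} we prove that the piston problem locks onto them. The two theorems are proved in Sections~\ref{s:5} and~\ref{s:6}.

\section{One step of the scheme}\label{s:2}

Replacing $(V,H,u)$ by $(V/\lambda^2,H/\lambda^2,u/\lambda)$, we can assume $\lambda=1$. By moving the base state slightly and relabeling the isentropes, all the cases we need reduce to
\begin{equation}\label{norm}
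c(p_0,h_0)=\sigma=P/Q,\qquad (p_+,h_+)=(p_0-s/2,\,h_0),\qquad 0<s\ll1 .
\end{equation}
Until the end of Section~\ref{s:5}, $\sigma$ is fixed and $o(1)$ refers to the limit $s\to0$. All constants $C,c_1,c_2,\dots>0$ and all $o(1)$ terms are locally uniform w.r.t.~$V\in\V$. Notice that $k=c_p/(2c)>0$.

Let $\psi(\alpha;U)$ be the change in velocity across a forward wave which runs into the state $U$ and raises its pressure by $\alpha$. For $\alpha>0$ it is determined by the shock relations $\psi^2=\alpha(v-v^*)$, $H^*-H=\alpha(v+v^*)/2$. For $\alpha\le0$ one has $\psi=\int_p^{p+\alpha}dp'/c(p',h)$. Both branches extend smoothly across $\alpha=0$, and both satisfy
\begin{equation}\label{psi}
\psi(\alpha;U)=\frac\alpha c\,(1-k\alpha)+O(\alpha^3),
\end{equation}
with $c,k$ evaluated at $U$. Hence $\psi$ is $\C^2$, with Lipschitz second derivatives. Elsewhere $k$ denotes the value at the base state.

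For a cell in the state $U$, denote by subscripts $-,+$ the values on its two faces, and put
\[
\alpha=p^*_--p,\qquad\beta=p^*_+-p,\qquad\sa=u^*_--u,\qquad\sfb=u-u^*_+ .
\]
The Riemann solver gives $\sa=\psi(\alpha;U)$ and $\sfb=\psi(\beta;U)$. Adjacent cells are related by
\begin{equation}\label{jump}
p_{j-1}-p_j=\alpha_j-\beta_{j-1},\qquad u_{j-1}-u_j=\sa_j+\sfb_{j-1}.
\end{equation}
The state after one time step is
\begin{equation}\label{step}
v'=v-\sa-\sfb,\qquad u'=u+\alpha-\beta,\qquad e'=e+(p+\alpha)\sa+(p+\beta)\sfb-\tfrac12(\alpha-\beta)^2 .
\end{equation}
We compare $e'$ with the energy at volume $v'$ on the old isentrope, along which $p_v=-c^2$ and $p_{vv}=4kc^4$. For any small $\alpha,\beta,\sa,\sfb$ this gives
\begin{equation}\label{heat0}
H_h\,(h'-h)=\alpha\sa+\beta\sfb-\tfrac12(\alpha-\beta)^2-\tfrac12c^2(\sa+\sfb)^2+\hbox{cubic terms}.
\end{equation}
Inserting (\ref{psi}), we find $p'-p=c(\alpha+\beta)+O(\alpha^2+\beta^2)$ and
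\begin{equation}\label{heat}
H_h\,(h'-h)=\frac{1-c}{c}(\alpha^2+\beta^2)-\frac{2k}3\alpha^3+O\Big(|1-c|\,|\alpha|^3+|\beta|(\alpha^2+\beta^2)+\alpha^4\Big).
\end{equation}
In particular $h'\ge h$ when the waves are small compared with $1-c$. This is the discrete entropy inequality. Any sequence with constant $p,u$ and arbitrary $h_j$ is a stationary solution.

\section{Discrete shocks with a periodic wake}\label{s:3}

Set
\[
\kappa=\frac{2k}{1-\sigma},\qquad\chi(y)=\frac1{1+e^{-y}},\qquad\theta(y)=e^{-|y|/4}.
\]

\begin{lemma}\label{l:prof}
For small $s$ there is a Lipschitz function $\bar U(\xi)$ such that, for every $\phi\in\R$, $\bar U(j-\sigma n-\phi)$ solves the scheme on $\Z$. It tends to the state at rest $(p_+,h_+)$ as $\xi\to+\infty$. As the integer $l\to\infty$, the pair $(\bar p,\bar u)(\xi-l/Q)$ tends to a limit $(p_-,u_-)(\xi)$, and $\bar h(\xi-l/Q)$ approaches a $P$-periodic sequence with values $h_1,\dots,h_P$. These satisfy
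\begin{equation}\label{RH}
\begin{gathered}
x\doteq p_--p_+=\sigma u_-,\qquad\frac1P\sum_iV(p_-,h_i)=v_+-\frac x{\sigma^2},\\
\frac1P\sum_iH(p_-,h_i)=H_++x\Big(v_+-\frac x{2\sigma^2}\Big).
\end{gathered}
\end{equation}
The function $p_-(\xi)$ has period $1/Q$ and depends continuously on $V,s$. With $y=\kappa s\xi$ and $'=d/d\xi$, one has
\begin{align}
&\bar p=p_0+s\big(\tfrac12-\chi\big)+o(s),\qquad 0<\bar\alpha=\kappa s^2\chi_y+o(s^2)\theta^2,\qquad\bar\beta=o(s^2)\theta^2,\label{P1}\\
&(\bar p,\sigma\bar u)'=\big(-\kappa s^2\chi_y+p_-'{\bf 1}_{y<0}\big)(1,1)+o(s^2)\theta^2,\qquad p_-'=o(s^2),\label{P2}\\
&0\le\bar h-h_0\le Cs^3,\qquad|\bar h'|\le Cs^4\big({\bf 1}_{y<0}+\theta^2\big).\label{P3}
\end{align}
\end{lemma}

\noindent{\bf Proof. 1.} We seek $U^n_j=U_m$ with $m=Qj-Pn$. Call $(p_m^*,u_m^*)$ and $F_m$ the values and the flux on the right face of the cell $m$. The left neighbor of this cell is $m-Q$, and one time step turns $U_m$ into $U_{m-P}$. Put
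\[
X_m=\Big((p_i^*,u_i^*)_{m+P-Q<i\le m},\ (U_i,\beta_i)_{m<i\le m+P}\Big).
\]
Given $X_m$, a value of $\alpha_{m+P}$ determines $U_m$ by (\ref{step}). It is fixed by the requirement $u_m^*=u_m-\psi(p_m^*-p_m;U_m)$, whose right hand side has derivative $2$ w.r.t.~$\alpha_{m+P}$ at a constant state. Traveling waves are thus the orbits of a $\C^2$ map $X_{m-1}=\Theta(X_m)$. By conservation, $\Theta$ preserves
\begin{equation}\label{I}
I(X_m)=\sum_{m<i\le m+P}U_i-\sum_{m+P-Q<i\le m+P}F_i .
\end{equation}

At a constant state, the linearized scheme decouples in the variables $r=p+cu$, $z=p-cu$ and $h$. The eigenvalues of $D\Theta$ are, respectively, the roots of
\begin{equation}\label{roots}
\mu^P=1-c+c\mu^Q,\qquad\mu^P=1-c+c\mu^{-Q},\qquad\mu^P=1 .
\end{equation}
Since $P,Q$ are coprime, the first two equations have no root on the unit circle other than $1$. This root is simple, except in the first equation when $c=\sigma$. For $c$ near $\sigma$, that equation has the additional root
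\begin{equation}\label{mustar}
\mu_*=1+\frac{2(\sigma-c)}{Q\sigma(1-\sigma)}+O(|\sigma-c|^2).
\end{equation}

\v{\bf 2.} By the center manifold theorem \cite{HPS}, near the base state there is a locally invariant $\C^2$ manifold, tangent to the center subspace, which contains all complete orbits that stay near this state. It can be chosen to be $\C^2$ in any parameters. As coordinates on it we take the values $p,u,\alpha$ in the cell $m+P$ and $\bh=(h_i)_{m<i\le m+P}$. The stationary solutions with $P$-periodic $h_j$ fill the hypersurface $\alpha=0$. A $\C^2$ function vanishing there is $\alpha$ times a $\C^1$ function. Hence $\beta=\alpha B$, and $\Theta$ acts by
\begin{equation}\label{nf}
p\mapsto p+\alpha A_1,\qquad u\mapsto u+\alpha A_2,\qquad\alpha\mapsto\alpha(1+\Lambda),\qquad\bh\mapsto{\sf R}\bh+O(\alpha^2),
\end{equation}
where ${\sf R}$ is the cyclic shift and $A_1,A_2,\Lambda,B\in\C^1$. Step 1 shows that $B=0$ and $1+\Lambda=\mu_*$ at every constant state, while $A_1=1/Q$ and $A_2=1/(Q\sigma)$ at the base state.

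\v{\bf 3.} Rescale $p=p_0+s\hat p$, $u=s\hat u$, $\alpha=s^2\hat\alpha$, $\bh=h_0+s^2\hat\bh$. Apart from the isometry ${\sf R}$, the map (\ref{nf}) becomes ${\rm id}+s({\sf F}+{\sf e}_s)$, where ${\sf F}$ is the vector field
\[
\dot{\hat p}=\hat\alpha/Q,\qquad\dot{\hat u}=\hat\alpha/(Q\sigma),\qquad\dot{\hat\alpha}=-2\kappa\hat p\hat\alpha/Q,\qquad\dot{\hat\bh}=0 .
\]
The error ${\sf e}_s$ vanishes for $\hat\alpha=0$, and tends to zero in $\C^1$ on bounded sets. The field ${\sf F}$ has the heteroclinic orbit $\hat p=\frac12-\chi$, $\hat\alpha=\kappa\chi_y$, traversed with $\dot y=-\kappa/Q$. The plane $\hat\alpha=0$ is normally repelling at $\hat p=-1/2$ and normally attracting at $\hat p=1/2$, at rate $\kappa/Q$. Hence the branch $\alpha>0$ of the strong unstable curve of the upstream state converges in $\C^1$, on compact sets, to this orbit. It is then attracted by the plane $\hat\alpha=0$.

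Give the label $\xi=0$ to the point of this curve where $p=p_0$, and the label $-1/Q$ to its image. Interpolate linearly in $p$, and extend by requiring that $\Theta$ lowers $\xi$ by $1/Q$. This defines $\bar U$. For bounded $y$, the first relations in (\ref{P1})-(\ref{P2}) follow from the $\C^1$ convergence. For large $|y|$, by (\ref{nf}) and its linearization, $\hat\alpha$ and $\partial_y\hat\alpha$ are bounded by $Ce^{-3|y|/4}$. Summing the increments in (\ref{nf}) and their derivatives, we obtain the limits and the remaining estimates. Finally, (\ref{RH}) states that $I$ has the same value at both ends of the orbit.
\endproof

The tangent map in Step 3 has bounded iterates along the forward orbit. We record this in the original variables, as follows.
\begin{itemize}
\item[{\bf (T)}] Let a tangent vector to the center manifold, at a point of the profile with $|y|\le2$, have components $\dot p,\dot u=o(1)$ and $\dot\alpha,\dot\bh=o(s)$. Then its forward iterates satisfy $\dot p,\dot u=o(1)$, $\dot\bh=o(s)$ and $\dot\alpha=o(s)\theta$.
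\end{itemize}

\section{Locking of the shock speed}\label{s:4}

Given $u_*$, put $p_*=p_++\sigma u_*$ and $f(\xi)=p_*-p_-(\xi)$. We write $f^\pm$ for the positive and negative parts of $f$.

\begin{proposition}\label{p:lock}
Let $s$ be sufficiently small. Assume that the integrals over one period satisfy
\begin{equation}\label{bal}
\int f^+\le2\int f^-,\qquad\int f^-\le2\int f^+ .
\end{equation}
Then the scheme locks at $\sigma$, and all its states lie within $Cs^{3/8}$ of the base state.
\end{proposition}

Notice that (\ref{bal}) always holds if $p_*$ is the mean value of $p_-$. If $p_-$ is not constant, it holds for all $p_*$ in an open interval.

We shall compare a state $U$ with a reference state $\tilde U$, writing $\delta$ for differences, as in $\delta p=p-\tilde p$. Define
\[
\A=\tfrac12(\delta u)^2+\B,\qquad\B=H(p,h)-H(\tilde p,h)-\delta p\,V(p,h),\qquad J=\delta p^*\,\delta u^* .
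\]
Then $\B=(\delta p)^2/(2c^2)+O(|\delta p|^3)$. Since $\B$ does not involve $\tilde h$, this relative energy is insensitive to the wake.

\begin{lemma}\label{l:cell}
Apply one step (\ref{step}) to both $U$ and $\tilde U$. Assume that both states are within $o(1)$ of the base state, and that
\[
\nu\doteq|\delta\alpha|+|\delta\beta|=o(1),\qquad\tilde\nu\doteq|\tilde\alpha|+|\tilde\beta|=o(1).
\]
Then
\begin{equation}\label{cell}
\begin{split}
\A'-\A+J_+-J_-\le{}&-\frac{1-\sigma}\sigma\big((\delta\alpha)^2+(\delta\beta)^2\big)+\frac{2k}\sigma(\tilde\alpha+\tilde\beta)(\delta p)^2\\
&+o(1)\big(\nu^2+\tilde\nu(\delta p)^2\big)+C\tilde\nu\big(|\delta p|+|\delta h|\big)|\delta h| .
\end{split}
\end{equation}
\end{lemma}

\noindent{\bf Proof.} One has the identities
\begin{align*}
J_--J_+&=\delta p\,(\delta\sa+\delta\sfb)+\delta u\,(\delta\alpha-\delta\beta)+\delta\alpha\,\delta\sa+\delta\beta\,\delta\sfb,\\
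\tfrac12(\delta u')^2-\tfrac12(\delta u)^2&=\delta u\,(\delta\alpha-\delta\beta)+\tfrac12(\delta\alpha-\delta\beta)^2 .
\end{align*}
Write $\sa+\sfb=(p'-p)/c^2+N$, where $N(U,\alpha,\beta)$ vanishes to second order in $\alpha,\beta$. Since $\B_p=\delta p/c^2$ and $\B_{\tilde p}=V(p,h)-V(\tilde p,h)$, we have
\begin{multline*}
\B_p\,(p'-p)+\B_{\tilde p}\,(\tilde p'-\tilde p)-\delta p\,(\delta\sa+\delta\sfb)\\
=(\tilde p'-\tilde p)\big[V(p,h)-V(\tilde p,h)-\delta p\,V_p(\tilde p,\tilde h)\big]-\delta p\,\delta N .
\end{multline*}
The bracket equals $(2k/\sigma^2+o(1))(\delta p)^2+O(|\delta p\,\delta h|)$. This produces the second term in (\ref{cell}). The last term is covered by the error terms there, because $|\delta N|\le C(\nu+\tilde\nu)\nu+C\tilde\nu^2(|\delta p|+|\delta h|)$.

Up to the same errors, the rest of $\B'-\B$ is $(\delta p'-\delta p)^2/(2\sigma^2)$. Here we use $\B_h=O((\delta p)^2)$ and $|h'-h|\le C(\nu+\tilde\nu)^2$. Moreover, up to terms $o(1)\nu+O(\tilde\nu(|\delta p|+|\delta h|))$,
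\begin{equation}\label{lin}
\delta p'-\delta p\simeq\sigma(\delta\alpha+\delta\beta),\qquad\delta\sa\simeq\delta\alpha/\sigma,\qquad\delta\sfb\simeq\delta\beta/\sigma .
\end{equation}
The remaining quadratic terms therefore add up to $(1-1/\sigma)((\delta\alpha)^2+(\delta\beta)^2)$.
\endproof

\noindent{\bf Proof of Proposition \ref{p:lock}. 1.} By (\ref{bal}), $f$ vanishes somewhere, so that $f,f'=o(s^2)$. We correct the profile so that it matches the piston at every phase. Let $\Gamma(y)=1-\chi-y\chi_y$, and set
\[
\tilde p=\bar p+f\,\Gamma,\qquad\tilde u=\bar u+f\,\Gamma/\sigma,\qquad\tilde h=\bar h .
\]
Then $(\tilde p,\tilde u)\to(p_*,u_*)$ as $\xi\to-\infty$. The bounds on $\bar\alpha,\bar\beta$ in (\ref{P1}) hold for $\tilde\alpha,\tilde\beta$ as well. By (\ref{P2}),
\begin{equation}\label{der}
(\tilde p,\sigma\tilde u)'=-\kappa s^2\chi_y\,(1,1)+o(s^2)\theta^2 .
\end{equation}
At time $n$ the reference is $\tilde U^n_j=\tilde U(j-\sigma n-\phi_n)$, where the phase $\phi_n$ will be chosen in Step 3. Functions of $y$ are evaluated at $y_j^n=\kappa s(j-\sigma n-\phi_n)$. The value of $f$ is the same in all cells, and is called $f_n$.

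\v{\bf 2.} Let $G$ be the difference between $\tilde U^{n+1}$ and the result of one step of the scheme applied to $\tilde U^n$. Write
\[
\phi_{n+1}-\phi_n=k\sigma f_n+\tau_n .
\]
For $|\tau_n|\le1$, we claim that the pressure and velocity components of $G$ satisfy
\begin{equation}\label{G}
\begin{split}
G^p+\sigma G^u&=2\tau_n\kappa s^2\chi_y+o(s^2)(|\tau_n|+|f_n|)\theta^2,\\
G^p-\sigma G^u&=O(s^2)|f_n|\theta^2+o(s^2)|\tau_n|\theta^2 .
\end{split}
\end{equation}
By (\ref{der}), the change of phase contributes $(\phi_{n+1}-\phi_n)\kappa s^2\chi_y$ to both $G^p$ and $\sigma G^u$, up to the stated errors. It remains to consider a fixed phase, where $\bar U$ is an exact solution.

By (\ref{jump}), the correction $f\Gamma$ changes $\alpha$ by $O(s)|f|\theta^2$ and $\beta$ by $O(s^2)|f|\theta^2$. Since $c-\sigma=O(s)$, this gives the second line in (\ref{G}). For $R=p+\sigma u$, the scheme reads
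\[
R_j'-R_j=c_j(R_{j-1}-R_j)+(c_j-\sigma)\beta_j-c_j(\sigma/c_{j-1}-1)\beta_{j-1}+\hbox{quadratic terms in }\alpha,\beta .
\]
The correction changes the last three terms only by $o(s^2)|f|\theta^2$. In the first term $\bar c_j=\sigma+k\sigma s(1-2\chi)+o(s)$, and the correction raises $c_j$ by $(2k\sigma+o(1))f\Gamma$. A Taylor expansion, with $(1-\sigma)\kappa=2k$, shows that at a fixed phase
\[
\tfrac12(G^p+\sigma G^u)=k\sigma f\kappa s^2\big[(1-2\chi)\Gamma-\Gamma_y\big]_y+o(s^2)|f|\theta^2 .
\]
The bracket equals $1-\chi$. This term thus cancels the part $k\sigma f_n$ of the change of phase, proving (\ref{G}).

\v{\bf 3.} Let $w=(\delta p,\delta u)$, $\rho=(\delta p+\sigma\delta u)/2$ and $z=(\delta p-\sigma\delta u)/2$. All sums and $\ell^2$ norms are over $j\ge0$. We choose
\[
\phi_0=s^{-9/8},\qquad\tau_n=2k\sigma\bar\rho,\qquad\bar\rho\doteq\kappa s\sum\chi_y\,\rho .
\]
With $\Omega(y)=\int_{-\infty}^y\theta$ and $\omega=1+\sqrt s\,\Omega$, define
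\[
\E^n=\sum\big(\omega\A+\Omega\,(\delta h)^2\big),\qquad\D^n=\sum\big(\nu^2+s^2\theta\rho^2+s^{3/2}\theta z^2+s\theta(\delta h)^2\big).
\]
Then $\E^0\le Cs^{7/8}$. We argue by induction, assuming that up to time $N$
\begin{equation}\label{boot}
\|w\|^2\le s^{3/4},\qquad|h-h_0|\le s^{3/4}.
\end{equation}
The next step of the scheme is then well defined, and Lemma~\ref{l:cell} applies in every cell. By Cauchy's inequality, $|\tau_n|\le Cs^{7/8}$ and $s\tau_n^2\le C\D$. In particular, the boundary is at $y_0^n\le-\kappa(s^{-1/8}+\sigma sn/2)$. From (\ref{jump}) and (\ref{lin}) we get
\begin{equation}\label{grad}
\sum(\rho_{j+1}-\rho_j)^2\le\sum(\delta\alpha)^2+o(1)\D,\qquad\sum|w_{j+1}-w_j|^2\le C\D .
\end{equation}
Since $\|\theta^{1/2}w\|^2\le C\D/s^2$, interpolation gives $\|\theta^{1/2}w\|_\infty^2\le C\D/s$. Therefore
\begin{equation}\label{cubic}
s^{3/2}\sum\theta|w|^3\le s^{3/2}\|w\|\,\|\theta^{1/2}w\|\,\|\theta^{1/2}w\|_\infty\le Cs^{3/8}\D .
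\end{equation}

\v{\bf 4.} We now estimate $\E^{n+1}-\E^n$. It has five contributions.

(a) Multiply the right hand side of (\ref{cell}) by $\omega^{n+1}=1+O(\sqrt s)$ and sum. By (\ref{P1}), the result is at most
\[
-\frac{1-\sigma}\sigma\sum\big((\delta\alpha)^2+(\delta\beta)^2\big)+\frac{2k\kappa}\sigma s^2\sum\chi_y\rho^2+o(1)\D .
\]

(b) Summing the fluxes by parts and accounting for the motion of the weight, we obtain
\[
\sum(\omega^{n+1}_{j+1}-\omega_j^{n+1})J_{j+1/2}+\sum(\omega_j^{n+1}-\omega_j^n)\A_j=-\frac{2\kappa}\sigma s^{3/2}\sum\theta z^2+o(1)\D .
\]
Indeed, to leading order $J=(\rho^2-z^2)/\sigma$ and $\A=(\rho^2+z^2)/\sigma^2$, while the weight moves with speed $\sigma+O(s^{7/8})$. The terms in $\rho^2$ cancel. The remainders are bounded by
\[
Cs^{3/2}\sum\theta\big(s^{3/4}|w|^2+|w|^3+|w|\nu+\nu^2+s^2(\delta h)^2\big),
\]
which is $o(1)\D$ by (\ref{cubic}).

(c) At the boundary $\delta u^*=u_*-\tilde u^*=O(\theta(y_0^n))$. The boundary flux is thus bounded by $C\theta(y_0^n)$. Its sum over all $n$ is $O(s)$.

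(d) Moving the reference by $G$ changes $\A$, to leading order, by
\[
-\big[\rho\,(G^p+\sigma G^u)+z\,(G^p-\sigma G^u)\big]/\sigma^2 .
\]
We have $\sum s^2\theta|\rho|\le C\sqrt{s\D}$ and $\sum s^2\theta|z|\le Cs^{1/4}\sqrt{s\D}$. By (\ref{G}) the total change is therefore
\[
-\frac{4k}\sigma s\bar\rho^2+o(1)(\D+sf_n^2).
\]
The higher order terms carry an additional factor $o(1)$.

(e) By (\ref{heat}), the increment of $\delta h$ is bounded by
\[
C\big[\nu^2+s^2\theta\nu+s^4\theta(|w|+|\delta h|)+s^3\theta|f_n|\big]+|\bar h^{n+1}_{\rm new}-\bar h^{n+1}_{\rm old}|,
\]
where the last term is due to the change of phase. By (\ref{P3}), $\Omega$ times this last term is at most $Cs^4\theta(|\tau_n|+|f_n|)$. Moreover $\Omega^{n+1}-\Omega^n\le-c_1s\theta$ and $|\delta h|\le Cs^{3/4}$. By Young's inequality, the increment of $\sum\Omega(\delta h)^2$ is at most
\[
-c_2s\sum\theta(\delta h)^2+o(1)(\D+sf_n^2).
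\]

\v{\bf 5.} The only positive main term is the second one in (a). Let $\rho(y)$ be the piecewise linear interpolant of the values $\rho_j$, extended as a constant to the left of the boundary. In the variable $t=\chi(y)$, the first nonzero eigenvalue $2$ of the Legendre operator $-\partial_t\,t(1-t)\partial_t$ yields the inequality used in \cite{KV}:
\[
\int\chi_y\rho^2\,dy\le\Big(\int\chi_y\rho\,dy\Big)^2+\frac12\int\rho_y^2\,dy .
\]
Call $M^2=\int\rho_y^2+(\int\chi_y\rho)^2$. Then $\rho(y)^2\le C(1+|y|)M^2$. Hence $\int\theta\rho^2\le CM^2$, and the sums in (a) and (d) can be replaced by integrals over $\R$ at a cost $o(1)sM^2$. By (\ref{grad}), three quarters of the dissipation in (a), together with the positive term and the main term in (d), are bounded by
\[
\frac{2ks}\sigma\Big[-\frac34\int\rho_y^2+\int\chi_y\rho^2-2\Big(\int\chi_y\rho\Big)^2\Big]+o(1)(\D+sM^2)\le-c_3sM^2+o(1)\D .
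\]
Since $s^2\sum\theta\rho^2\le CsM^2$, we conclude that
\begin{equation}\label{main}
\E^{n+1}-\E^n+c_4\D^n\le o(1)\,sf_n^2+C\theta(y_0^n).
\end{equation}

\v{\bf 6.} We now use (\ref{bal}). Regard $f_n=f(-\phi_n)$ as a periodic function of the phase. Multiplying its negative part by a suitable constant in $[\frac12,2]$, we obtain a function with zero mean. Call $W(\phi)$ its periodic primitive. Then $W'f\ge f^2/2$, $|W'|\le2|f|$, and both the oscillation of $W$ and the Lipschitz constant of $W'$ are $o(s^2)$. Hence
\[
W(\phi_{n+1})-W(\phi_n)\ge c_5f_n^2-C\tau_n^2,\qquad\hbox{so that}\qquad s\sum_{n\le N}f_n^2\le Cs^3+C\sum_{n\le N}\D^n .
\]
Together with (\ref{main}), this gives
\begin{equation}\label{final}
\E^{N+1}+\sum_{n\le N}\big(\D^n+sf_n^2\big)\le Cs^{7/8}.
\end{equation}
By (\ref{heat}), in every cell we also have
\[
0\le h^{N+1}_j-h_0\le C\sum_{n\le N}(\tilde\nu^2+\nu^2)\le Cs^3+C\sum_{n\le N}\D^n\le Cs^{7/8}.
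\]
Thus (\ref{boot}) holds at time $N+1$, and hence for all times.

\v{\bf 7.} By (\ref{final}), the increments of $\phi_n$ are square summable, so $|\phi_n-\phi_0|\le C\sqrt n$. Moreover $\|w^n\|$ is bounded. For fixed $s$, the squared $\ell^2$ distance between $(p^n,u^n)$ and the step from $(p_*,u_*)$ to $(p_+,0)$ at $j=\sigma n$ is therefore $O(\sqrt n)$. Both are constant for $j>n$. Multiplying by $\ve$, with $n\ve\to t$, we obtain convergence in $\L^2$ and in $\L^1$.
\endproof

\section{Generic equations of state}\label{s:5}

\begin{lemma}\label{l:gen}
Assume $P\ge2$ and $V_{hh}(p_0,h_0)\ne0$, and fix a sufficiently small $s$. Then there are equations of state arbitrarily close to $V$, and equal to $V$ for $p$ near $p_0$, for which $p_-(\xi)$ is not constant.
\end{lemma}

\noindent{\bf Proof. 1.} Assume that $p_-$ is constant for $V$, since otherwise there is nothing to prove. Consider the two orbits $\bar U(i/Q)$ and $\bar U((i+\frac12)/Q)$, $i\in\Z$. Call $p_i$ the pressures in the first orbit, and choose $m$ with $\kappa sm/Q=1+O(s)$. The pressure is monotone along each orbit. Near the index $m$ the pressures of the two orbits interlace, with gaps $\ge c_1s^2$, while the face values differ from the cell values by $\bar\beta=o(s^2)$.

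For $l=1,\dots,P$, let $B_l(p)$ be smooth, equal to $p-p_{m+l}$ for $|p-p_{m+l}|\le c_1s^2/4$, and zero for $|p-p_{m+l}|\ge c_1s^2/2$. For small $\mu\in\R^{P-1}$ define
\[
H^\mu=H+\sum_{l=1}^{P-1}\mu_l\,(B_l-B_{l+1}),\qquad V^\mu=H^\mu_p .
\]
The forward waves in the profile are shocks, which involve the equation of state only at their end states. Hence the second orbit is unchanged, and $p_-$ still takes its old value. The first orbit depends on $\mu$ in a $\C^1$ way. We shall prove that its wake $\bh=(h_1,\dots,h_P)$ has a derivative of rank $P-1$ at $\mu=0$.

\v{\bf 2.} A dot will denote a derivative in one of the directions $\mu_l$. Pressures and entropies of cells are computed from $(v,e)$ with the unperturbed equation of state.

Near $p_{m+l}$, adding $\mu B_l$ to $H$ amounts to a translation of the $v$-$e$ plane by $\mu(1,-p_{m+l})$. At given $(v,e)$, this raises the pressure seen by the Riemann solver by $c^2\mu+O(\mu^2)$. For the backward wave in the cell $m+l$ we thus have
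\begin{equation}\label{kick}
\dot\beta/c-\dot\sfb=\sigma+o(1).
\end{equation}
In the cell $m+l+1$ the sign is opposite. In all other cells the left hand side is $o(1)$ times the variation of the orbit. The perturbation also changes $\psi$ for the forward shocks having one end state in the support of $B_l$. By the shock relations, these changes have derivatives $\pm\sigma/2+o(1)$.

Thus $\dot X_i$ solves the linearization of $\Theta$ along the orbit, with a forcing term supported on a bounded number of indices. As $s\to0$, the forcing converges to the difference of two copies of one sequence, shifted by one index.

\v{\bf 3.} Along the orbit, $D\Theta$ is uniformly close to its value at the base state. It therefore has an invariant splitting into a stable part, an unstable part, and the tangent space to the center manifold, and this splitting converges to the spectral one as $s\to0$. The stable and unstable components of $\dot X_i$ are bounded by $Ce^{-c_2|i-m|}$. Upstream of the forcing, the center component is a change of phase, which we normalize to zero.

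Downstream of the forcing, the center component is annihilated by $dI$. Indeed, this is true of $\dot X_i$, and also of its decaying components, because $I$ is conserved. Consider first the limiting system with constant coefficients, forced by one of the two copies. By (\ref{heat0}), no variation of $h$ is produced. The condition $dI=0$ excludes a constant $z$ and a linearly growing $r$. The center component is thus a constant $r$, which cancels between the two copies.

For small $s$, just after the forcing, the center component therefore has $\dot p,\dot u=o(1)$. It has $\dot\bh=O(s^2)$, because by (\ref{heat0}) each step changes $\dot h$ by $O(s^2)$ times the size of the variation. It also has $\dot\alpha=o(s)$. To see this, take the component of $I$ corresponding to $r$. On the center manifold, its derivative w.r.t.~$\alpha$ is bounded away from zero, while those w.r.t.~$p,u,\bh$ are $O(s)$. Hence {\bf (T)} applies.

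\v{\bf 4.} Linearizing (\ref{heat0}), we find in every cell, up to $o(s^2)$ times the size of the variation,
\begin{align*}
\dot h'-\dot h&\simeq\bar\alpha\Big[\Big(\frac1c-1\Big)\dot\alpha+(1-c)\dot\sa+\dot\beta-c\,\dot\sfb\Big]\\
&=\bar\alpha\Big[\Big(\frac1c-1\Big)(\dot u'-\dot u)-(1-c)(\dot v'-\dot v)+\Big(\frac{\dot\beta}c-\dot\sfb\Big)\Big].
\end{align*}
We sum over one residue class of indices modulo $P$, that is, over the history of one cell of the grid. Fix a large $L$. By (\ref{heat}) and Step 3, the indices with $|i-m|>L$ contribute $O(s^2e^{-c_2L})+o(s^2)$. For $|i-m|\le L$ we can freeze $\bar\alpha$ and $c$. The first two terms then telescope, and obey the same bound. Letting $s\to0$ and then $L\to\infty$, from (\ref{kick}) we obtain
\[
\partial\bh/\partial\mu_l=\sigma\bar\alpha_m\,({\bf e}_l-{\bf e}_{l+1})+o(s^2),\qquad l=1,\dots,P-1,
\]
where ${\bf e}_l$ is the unit vector of the class of $m+l$. Since $\bar\alpha_m\ge c_3s^2$, these vectors are linearly independent.

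\v{\bf 5.} Suppose that the pressure $p_-$ behind the first orbit were independent of $\mu$ near $0$. By (\ref{RH}), both $\sum V(p_-,h_i)$ and $\sum H(p_-,h_i)$ would be constant on a manifold of wakes of dimension $P-1$. This manifold is transversal to $(1,\dots,1)$, so it contains points where the $h_i$ are not all equal. At such points the gradients of the two sums are independent, because $V_{hh}\ne0$ makes $V_h/H_h$ strictly monotone in $h$. Their common level set thus has dimension $P-2$, a contradiction. Hence, for some arbitrarily small $\mu$, the two orbits have different values of $p_-$.
\endproof

\noindent{\bf Proof of Theorem \ref{t:1}.} Fix $\sigma$ and an integer $N$. Consider the set of $V\in\V$ for which $p_-$ is not constant for some $s<1/N$, small enough that Proposition~\ref{p:lock} applies to all nearby equations of state. This set is open, because $p_-$ depends continuously on $V$. It is dense by Lemma~\ref{l:gen}, since $V_{hh}(p_0,h_0)\ne0$ is a dense condition. The intersection of these sets over all $\sigma,N$ is residual.

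For $V$ in this intersection, take such an $s$, and let $p_*$ be the mean value of $p_-$. The inequalities (\ref{bal}) are then strict, and they persist under small changes of $p_+,h_+,u_*,\lambda,V$. For all these parameters the scheme locks at $\sigma$. Since $\Sigma$ is strictly increasing in $u_*$, the condition $\Sigma=\sigma/\lambda$ excludes only a closed set with empty interior. All the remaining data are misresolved.
\endproof

\section{Analytic equations of state}\label{s:6}

We now take $Q=q$ and $P=q-1$, and assume (\ref{nondeg}). Call $U_{\rm ex}$ the state behind the exact shock of speed $\sigma$ running into $U_+$. Then $p_{\rm ex}-p_+=s+O(s^2)$ and $h_{\rm ex}-h_+=\frac1{12}V_{pp}s^3+O(s^4)$. We say that a profile is {\bf clean} if it tends to the constant state $U_{\rm ex}$ as $m\to-\infty$.

We must show that, for most small $s$, some profile is not clean. Rather than estimate the wake of a weak shock, we use analytic continuation twice. First we continue in $s$ up to $s\approx1/q$, where the profile is described by a scalar equation. Then we continue the scalar equation to a parameter value where the wake can be detected by hand.

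\subsection{The scalar equation.}
For $a>0$, set $y_\pm=1\pm a$ and consider
\begin{equation}\label{Y}
Y(\xi)=\frac12\int_\xi^{\xi+1}Y^2+\frac{1-a^2}2,\qquad\hbox{so that}\qquad2Y'(\xi)=Y(\xi+1)^2-Y(\xi)^2 .
\end{equation}
Define
\[
{\sf d}(y_0,y_1)=\int_{y_0}^{y_1}(y_1^2-y^2)\,dy=\tfrac13(y_1-y_0)^2(2y_1+y_0),\qquad D(\xi)=\sum_{l\in\Z}{\sf d}\big(Y(\xi+l),Y(\xi+l+1)\big).
\]

\begin{lemma}\label{l:scalar}
Up to translation, (\ref{Y}) has a unique solution which tends to $y_+$ from below as $\xi\to+\infty$. For $a<1$ this solution is positive. There are arbitrarily small values of $a$ such that $D(\xi)>\frac43a^3$ for some $\xi$.
\end{lemma}

\noindent{\bf Proof. 1.} Put $t=-\xi$ and apply $1+d/dt$ to the integral equation. This gives a retarded differential equation. Its characteristic roots at an equilibrium $y$ are $-1$ and the solutions of $y(1-e^{-\mu})/\mu=1$. These satisfy $|\mu-y|=|y|e^{-{\rm Re}\,\mu}$. Hence the only root that can lie on the imaginary axis is $\mu=0$, for $y=1$, and it is simple. By continuation from $y=0$, there is no unstable root for $y<1$, and exactly one, $\mu>0$, for $y>1$. By the stable and unstable manifold theorems \cite{HV}, $y_-$ is exponentially stable and $y_+$ has a one dimensional unstable manifold. This proves uniqueness.

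For large $\xi$, the solution is a series $y_+-\sum_{l\ge1}b_le^{-l\mu\xi}$ with $b_1=1$. The $b_l$ satisfy a quadratic recursion with bounded coefficients, so the series converges and is analytic in $a$.

\v{\bf 2.} We continue $Y$ to the left. The integral equation keeps $Y<y_+$, and for $a<1$ also $Y>y_-$. The differential equation keeps $Y>-y_+$. Moreover
\[
(Y')^2=\Big(\frac14\int_\xi^{\xi+1}Y^4-\frac{Y^3}3\Big)' .
\]
Therefore $Y'\to0$ at $-\infty$, and $Y$ tends to an equilibrium. This cannot be $y_+$, because the quantity in parentheses is monotone and not constant. Thus $Y\to y_-$. By Step 1 the convergence is exponential, uniformly for nearby complex $a$. Hence $D(\xi)$ is analytic in $a\in\,]0,\infty[$.

\v{\bf 3.} Integrating the identity $(Y^2)'=\frac23\big(Y(\xi+1)^3-Y(\xi)^3\big)-{\sf d}$, we see that the periodic function $D$ has mean value $\frac43a^3$.

Take $a=4$, and let $\xi_0$ be the largest zero of $Y$. By (\ref{Y}), $Y$ is increasing on $[\xi_0,\infty[$. Since $-Y'\le Y^2/2$, we have $Y\le0$ on $]-\infty,\xi_0]$. The terms with $l<0$ in $D(\xi_0)$ are thus nonpositive, and
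\[
D(\xi_0)\le\int_0^5(25-y^2)\,dy=\frac{250}3<\frac{256}3=\frac43a^3 .
\]
By analyticity, $D(\xi_0)\ne\frac43a^3$ for all $a$ outside a discrete set. For these values $D$ is not constant, and exceeds its mean somewhere.
\endproof

\subsection{Continuation of the profiles.}
Consider the following analytic version of the scheme. For forward waves we always use the shock branch of $\psi$. For backward waves we always use the shock branch if $V_h<k$, and the rarefaction branch if $V_h>k$. The formulas in Section~\ref{s:2} remain valid, and $\Theta$ becomes analytic.

Since $Q-P=1$, all roots in (\ref{roots}) other than $\mu_*$ lie in the closed unit disc. For the second equation this is immediate, and for the first it follows by continuation from $c=1$. At $U_+$ we have $\mu_*>1$. The strong unstable curve has an analytic parametrization $X(\zeta,s)$ with $\Theta X(\zeta,s)=X(\mu_*\zeta,s)$, and with $p>p_+$ for small $\zeta>0$. We study the orbit through $X(\zeta,s)$ for any $\zeta>0$. In this subsection the constants do not depend on $q$, and $a\doteq kqs$.

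\begin{lemma}\label{l:apriori}
There are $a_*,q_*$ such that, for $a\le a_*$ and $q\ge q_*$, these orbits exist for all $m$ and stay within $Cs$ of the base state. Such an orbit is clean if and only if $h_m\le h_{\rm ex}$ for all $m$. Moreover, one can choose $a_1<a_*$ such that, for $a=a_1$ and all large $q$, none of them is clean.
\end{lemma}

\noindent{\bf Proof. 1.} Let $r,z=\frac12(p-p_+\pm c_+u)$, and denote by $r_i^*,z_i^*$ their values on the right face of the cell $i$. Put
\[
t_i=|z_i|+|z_i^*|+|h_i-h_+|,\qquad T_m=(z_m^*)^2+\sum t_i^2 .
\]
Here and in Steps 2 and 3, sums are over $m<i\le m+P$. We prove by descending induction that $0<r_m^*\le2s$ and $T_m\le C_0s^2$, with $C_0$ to be chosen. This is true for large $m$.

If it holds for all indices $>m$, then $X_m$ is well defined and its components are within $Cs$ of the base state. Since $1-c\ge1/q-Cs$, for small $a_*$ formula (\ref{heat}) gives $h'-h\ge(\alpha^2+\beta^2)/(2q)$ at every step. In particular $h_i\ge h_+$. We also have $|\beta_i|\le Ct_i$ and $r_i-r_i^*=O(t_i(r_i^*+t_i))$.

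\v{\bf 2.} Let $\A_i$ be the relative energy of $U_i$ w.r.t.~$U_+$. The component $E+p_+v$ of (\ref{I}) gives
\begin{equation}\label{EI}
\sum\big(\A_i+H(p_+,h_i)-H(p_+,h_+)\big)=\frac{(r_m^*)^2-(z_m^*)^2}{c_+}+\sum\frac{(r_i^*)^2-(z_i^*)^2}{c_+}\,.
\end{equation}
Up to cubic terms, $\A_i=((r_i^*)^2+z_i^2)/c_+^2$. Since $c_+<1$ and $h_i\ge h_+$, it follows that
\begin{equation}\label{T}
T_m\le C(r_m^*)^2+C\sum(r_i^*)^3,
\end{equation}
with $C$ independent of $C_0$. Next, take the linear combination of conserved quantities whose differential at $U_+$ is $dr$. Its flux, expanded along the forward wave, is $c_+r+kc_+r^2$ plus higher order terms. The corresponding component of (\ref{I}) gives
\[
c_+r_m^*=\sum\big((1-c_+)r_i^*-k(r_i^*)^2\big)+O\Big((r_m^*)^2+T_m+\sum\big((r_i^*)^2/q+t_ir_i^*\big)\Big).
\]
We use $t_ir_i^*\le q^{-1/2}(r_i^*)^2+q^{1/2}t_i^2$, the bound (\ref{T}), and $c_+=\sigma(1-ks+O(s^2))$. For $\varrho_i=r_i^*/s$ we obtain
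\begin{equation}\label{rho}
\varrho_m=\frac1P\sum\varrho_i\Big[1+a(1-\varrho_i)+O\big(a/\sqrt q\big)\Big].
\end{equation}
Hence $0<\varrho_m\le2$. By (\ref{T}), the induction closes if $C_0$ is large.

\v{\bf 3.} Along each residue class modulo $P$, the values $h_m$ increase as $m\to-\infty$. Thus a clean orbit has $h_m\le h_{\rm ex}$.

Conversely, assume this bound. The wave strengths are square summable, so every limit point of the orbit is a stationary solution $(p,u,\bh)$ satisfying (\ref{RH}), with $h_+\le h_i\le h_{\rm ex}$. The volume relation in (\ref{RH}) shows that $p$ is within $O(s^2)$ of $p_+$ or of $p_{\rm ex}$. Call $(p^\circ,u^\circ,h^\circ)$ the corresponding end state of the exact shock. The analog of (\ref{EI}) at this state reads
\[
\frac1P\sum\big(H(p^\circ,h_i)-H(p^\circ,h^\circ)\big)=\frac{(p-p^\circ)^2}2\Big(\frac1{\sigma^2}-\frac1{\hat c^2}\Big),
\]
where $\hat c$ is a mean value of the sound speed between $p$ and $p^\circ$. Near $U_+$ we have $\hat c<\sigma$, which forces $h_i=h_+$ for all $i$. This is impossible, because some heat has been produced. Near $U_{\rm ex}$ we have $\hat c>\sigma$, which forces $p=p_{\rm ex}$ and $h_i=h_{\rm ex}$. The orbit is thus clean.

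\v{\bf 4.} Fix $a=a_1<\min\{a_*,1\}$ as in Lemma~\ref{l:scalar}, and assume that there are clean orbits for a sequence $q\to\infty$. Shift the index so that $m=0$ is the largest one with $\varrho_m\ge1/2$, and regard $\varrho_m$ as a function of $\xi=m/q$. By (\ref{rho}), a subsequence converges locally uniformly to a solution of
\[
\varrho(\xi)=\int_\xi^{\xi+1}\big(\varrho+a\varrho(1-\varrho)\big),\qquad\varrho(0)=\tfrac12,\qquad0\le\varrho\le\tfrac12\quad\hbox{for }\xi>0 .
\]
Integrating this equation gives $\int_0^\infty\varrho<\infty$, so that $\varrho(+\infty)=0$. Hence $Y=1+a-2a\varrho$ is the solution in Lemma~\ref{l:scalar}.

All terms in $D$ are nonnegative. For $\xi$ in some interval, a fixed finite part of the sum thus exceeds $\frac43a^3$. Since $T_m\le C_0s^2$, we can choose the residue class so that $t_i=O(s/\sqrt q)$ in the corresponding cells $i$ and in their left neighbors. In these cells, with $\xi=i/q$, as $q\to\infty$ we have
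\[
q(1-c)\to Y(\xi),\qquad2kq\,\alpha\to Y(\xi)-Y(\xi-1),\qquad q\beta\to0 .
\]
By (\ref{heat}), $4k^2q^3(h'-h)\to{\sf d}(Y(\xi-1),Y(\xi))$. On the other hand, $4k^2q^3(h_{\rm ex}-h_+)\to\frac43a^3$. Therefore $h_m>h_{\rm ex}$ for some $m$, a contradiction.
\endproof

\noindent{\bf Proof of Theorem \ref{t:2}. 1.} Fix a large $q$ and let $s_1=a_1/(kq)$. Call $Z$ the set of $s\in\,]0,s_1]$ for which the orbit of the analytic scheme through $X(1,s)$ is clean. By Lemma~\ref{l:apriori}, $Z$ is closed and $s_1\notin Z$.

At $U_{\rm ex}$ we have $\mu_*<1$. The stationary solutions thus form a normally attracting manifold of fixed points of $\Theta^P$ there, and the iterates of $\Theta^P$ converge uniformly on a complex neighborhood. Near each point of $Z$, the limit of the orbit is therefore analytic in $s$, and $Z$ is the zero set of an analytic function. By the identity theorem, $Z$ is discrete.

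\v{\bf 2.} Let $s$ be small, and suppose that the profiles of the exact scheme in Lemma~\ref{l:prof} are clean for all phases. We claim that $s\in Z$.

The oscillation of $\bh$ changes by $O(\alpha^2)$ at each step and vanishes at both ends of the orbit. Summing from the nearer end, where $\alpha$ decays geometrically with ratio $1-c_1s$, we bound it by $C\alpha_m^2/s\le Cs\alpha_m$. The $\C^1$ function $B=\beta/\alpha$ vanishes at constant states. Hence
\[
\beta_m=(B_0+o(1))\,\alpha_m^2
\]
for a constant $B_0$, uniformly in $m$. To compute $B_0$, let $z=\int^pdp'/c(p',h_m)-u$. For $i$ at bounded distance from $m$, formulas (\ref{psi})--(\ref{heat}) give
\begin{align*}
z_{i+Q}-z_i&=2\beta_i/\sigma+o(\alpha_m^2),\\
z_{i-P}-z_i&=2\beta_i+(1-\sigma)(V_h-k)\alpha_i^2+o(\alpha_m^2).
\end{align*}
We add these relations along a closed loop made of $P$ steps of the first kind and $Q$ steps of the second. This yields $B_0=(1-\sigma)(k-V_h)/4\ne0$.

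All forward waves in the profiles are thus shocks, and all backward waves are of the type selected in the analytic scheme. The two schemes then have the same branch of the strong unstable curve, and $s\in Z$.

\v{\bf 3.} Now let $s\notin Z$ be small, so that some profile is not clean. If $p_-$ is not constant, then (\ref{bal}) holds on an interval, and we choose $p_*\ne p_{\rm ex}$ in it.

If $p_-$ is constant, we take $p_*=p_-$, and again $p_*\ne p_{\rm ex}$. Otherwise, by (\ref{RH}), the mean of the points $(V,H)(p_{\rm ex},h_i)$ would be $(V,H)(p_{\rm ex},h_{\rm ex})$. Since $V_{hh}\ne0$, the curve $h\mapsto(V,H)(p_{\rm ex},h)$ is strictly convex. All $h_i$ would then equal $h_{\rm ex}$, and all profiles would be clean.

In both cases, by Proposition~\ref{p:lock} the scheme locks at $\sigma$ for $u_*=(p_*-p_+)/\sigma$. The exact shock driven by this piston has speed $\sigma$ only if $p_*=p_{\rm ex}$. The data are therefore misresolved.
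\endproof

\end{document}
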